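# Special cycles and the Bloch–Kato conjecture in weight zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be the $p$-adic Galois representation, normalized to have weight zero, of a self-dual or conjugate self-dual cuspidal representation of $\mathrm{GL}_{2r+1}$ of minimal regular weight. Under a condition on the Zariski closure of its image and a local condition, we prove that its Bloch–Kato Selmer group vanishes. This holds for all $r$ and $p$, with no hypothesis on the residual representation. It implies the rank part of the Bloch–Kato conjecture at both near-central points.

## 1. Introduction

Bloch and Kato [BK] predict that a geometric Galois representation which is pure of weight zero has trivial Selmer group. In higher rank, the known cases come from adjoint representations, whose Selmer groups are tangent spaces of deformation rings. We prove the prediction for the standard representations in the middle cohomology of unitary Shimura varieties of signature $(2r,1)$. To do so, we restrict relations among special cycles from a larger Shimura variety and obtain Galois cohomology classes that ramify at one prescribed prime.

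### 1.1. Setup and notation

Let $k$ be a CM or totally real field with complex conjugation $c$. Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Throughout,
$$r\ge1,\qquad m=2r+1,\qquad n=r+1.$$
Let $\Pi$ be a cuspidal automorphic representation of $\mathrm{GL}_m(\mathbb A_k)$ with $\Pi^c\cong\Pi^\vee$, such that $\Pi_\infty$ has the infinitesimal character of the trivial representation. Then $\Pi$ is tempered, and there is a semisimple representation $\rho:G_k\to\mathrm{GL}_m(\overline{\mathbb Q}_p)$ compatible with $\Pi$ at all finite places [Sh, Ca]. We normalize it by $L(s,\rho)=L(s,\Pi)$. It is pure of weight zero, with Hodge–Tate weights $-r,\dots,r$.

Let $\mathbf G$ be the Zariski closure of $\rho(G_k)$. We impose two conditions.

* **(A)** The group $\mathbf G$ contains a conjugate of $\mathrm{Sym}^{m-1}\mathrm{SL}_2$. If $k$ is CM, then $\rho$ is not self-dual.
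* **(B)** The factor $L(s,\Pi_v)$ has no pole at $s=0$ for at least one finite place $v$, and for every $v$ at which the parameter of $\Pi_v$ has nonzero monodromy.

The first part of (A) holds if $\Pi_v$ is a twist of the Steinberg representation for some $v\nmid p$. Self-dual representations are treated over the totally real field to which they descend. Given (A), the first part of (B) is automatic unless $\mathbf G\subset\mathrm{SO}_m$. The second part holds at every place where $\Pi_v$ is a twist of the Steinberg representation.

### 1.2. Selmer groups

**Theorem 1.1.** *Assume (A) and (B). Then*
$$H^1_f(k,\rho)=0\qquad\text{and}\qquad\dim H^1_f(k,\rho^\vee(1))=\operatorname{ord}_{s=0}L(s,\rho).$$
*If $k$ is CM, this order of vanishing is $[k:\mathbb Q]/2$.*

Since $L(1,\rho^\vee)\ne0$, this is the rank part of the Bloch–Kato conjecture for $\rho$ and $\rho^\vee(1)$. For CM fields both points are non-critical. We make no claim about leading terms.

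**Corollary 1.2.** *Let $k$ be a CM field and $A$ a modular elliptic curve without complex multiplication over its totally real subfield $k^+$. Let $\psi$ be a finite order character of $G_k$ with $\psi^c=\psi^{-1}$ and $\psi^2\neq1$. For all $r$ and $p$, the representation $\rho=\mathrm{Sym}^{2r}(V_pA)(-r)\otimes\psi$ satisfies*
$$H^1_f(k,\rho)=0,\qquad \dim H^1_f(k,\rho^\vee(1))=[k^+:\mathbb Q].$$

### 1.3. Special cycles and ramified classes

Theorem 1.1 follows by global duality from Theorem 4.1. After a base change, that theorem gives, for many inert primes $q$, a class in $H^1(\rho^\vee(1))$ that is ramified at $q$ and lies in $H^1_f$ everywhere else.

The construction starts from an elementary fact. A self-dual Hermitian lattice of rank $2r+1$ contains no primitive $(r+1)$-tuple whose Gram matrix is divisible by $q$. The corresponding special cycle on a Shimura variety $S$ of dimension $2r$ is therefore zero. Its integral version is not zero: it is a sum of supersingular components at $q$.

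After a Hecke projection, the corresponding combination of Fourier coefficients vanishes on all modular forms. We use this to write the cycle as the restriction of a homologically trivial cycle on a larger Shimura variety $S'$. The relative cohomology of $(S',S)$ then yields the class. Its ramification at $q$ is a Fourier coefficient of a theta lift, which is nonzero because $L(1,\Pi)\ne0$.

We now compare with earlier work. Bounding weight zero Selmer groups by classes ramified at one prime is the method of Flach [Fl], who treated the symmetric square of an elliptic curve. Related classes have been constructed on Picard modular surfaces from modular units [PS, LSZ], and on quaternionic Hilbert modular surfaces [Wa]. Sangiovanni Vincentelli and Skinner have used relative cohomology to construct Euler systems from Eisenstein classes.

In arbitrary rank, Newton and Thorne [NT1] and A'Campo, Hevesi, Thorne and Whitmore [AHTW] prove vanishing theorems for adjoint Selmer groups. These reach summands of adjoint representations, such as untwisted even symmetric powers. Theorem 1.1 requires no such realization, and applies for instance when $\mathbf G\supset\mathrm{SL}_m$. The higher rank results of [LTXZZ] concern weight $-1$.

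Passing to a larger lattice is Borcherds' embedding trick [Bo, §8]. We use it with theta series without common zeros, as in [YZZ] and [Li]. When $S$ is replaced by a CM point, restricting relations among special divisors to obtain numbers with prescribed factorization is the technique of Viazovska [Vi] and Ehlen [Eh].

We quote the endoscopic classification for unitary groups [Mok, KMSW], on the same footing as [LTXZZ]. We also quote the theorem of Xiao and Zhu [XZ] on supersingular cycles.

## 2. Preliminaries

Until Section 5 we work under the following assumption.

**Assumption 2.1.** The field $k=E$ is CM, with totally real subfield $F\ne\mathbb Q$, and the first part of (A) holds. There is a nonempty finite set $R$ of finite places of $F$ such that:

1. $\Pi$ is unramified outside $R$, and its local $L$-factors above $R$ have no pole at $s=0$.
2. Every rational prime that equals $2$, ramifies in $E$, or lies below $R$ splits in some imaginary quadratic subfield of $E$.

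Thus $E/F$ is unramified at all finite places and split at $R$. Fix $v_0\in R$. We write $\mathbb A$ for the adeles of $F$ and $Q(x)$ for the Gram matrix of a tuple $x$. Unless stated otherwise, cohomology is geometric étale cohomology with coefficients in $\overline{\mathbb Q}_p$.

### 2.1. Unitary Shimura varieties

Fix an inert place $u$. Let $V$ be the Hermitian space of dimension $m$ that has signature $(m-1,1)$ at one real place, is positive definite at the others, and whose determinant is a norm at every finite place except $u$. Put $N=4n+1$, let $P=E^{N-m}$ with the standard form, and let $V'=V\oplus P$.

Choose lattices $L\subset V$ and $L_P\subset P$ that are self-dual away from $u$ and equal $\varpi_u$ times their duals at $u$. This is possible because $m$ is odd and $N-m$ is even.

Let $H=\mathrm U(V)$ and $H'=\mathrm U(V')$. We use neat levels $K$ and $K'$ that are the stabilizers of $L$ and $L\oplus L_P$ outside $R$, with $K'\cap H(\mathbb A_f)=K$. They define smooth projective Shimura varieties $\iota:S\to S'$ over $E$, of dimensions $2r$ and $N-1$.

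For an inert place $q\neq u$, let $V^{(q)}$ be the totally positive definite space whose finite completions are those of $V$, except that the form at $q$ is multiplied by $\varpi_q$. Its unitary group $H^{(q)}$ satisfies $H^{(q)}(\mathbb A_f)=H(\mathbb A_f)$. We write $\Lambda$ for $L_q$ regarded as a lattice in $V_q^{(q)}$.

**Theorem 2.2** ([Mok, KMSW, Sh]; see [LTXZZ, §3.2 and Appendix C] for this formulation). *There is a tempered irreducible representation $\pi$ of $H(\mathbb A_f)$, spherical outside $R$ and with base change $\Pi$ or $\Pi^\vee$, such that:*

1. *$\pi$ has multiplicity one in $C^\infty(H^{(q)}(F)\backslash H(\mathbb A_f))$;*
2. *the $\pi^\vee$-isotypic part of $\varinjlim_K H^{2r}(S)(r)$ is $\rho^\vee\otimes\pi^\vee$.*

*Among the constituents of these spaces that are spherical outside $R$, the representations $\pi$ and $\pi^\vee$ are determined by almost all their components.*

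Fix a nonzero pure tensor $f\in\pi$, spherical outside $R$. It gives a function on $H^{(q)}(F)\backslash H(\mathbb A_f)$, defined up to a scalar, and a Galois equivariant map
$$\mathrm{pr}:H^{2r}(S)(r)\longrightarrow\rho^\vee .$$

### 2.2. Hermitian modular forms

Let $G=\mathrm U(n,n)$, with Siegel Levi subgroup $\mathrm{GL}_n/E$. Fix a Hecke character $\chi$ of $E$ extending the quadratic character of $E/F$. We use $\chi^a$ to define the Weil representation of $G$ for a Hermitian space of dimension $a$. The unitary group of that space acts linearly.

Let $\mathcal A_a$ be the space of holomorphic automorphic forms on $G(\mathbb A)$ whose archimedean type is that of theta series of definite spaces of dimension $a$. A form $\Phi\in\mathcal A_a$ has Fourier coefficients $\Phi(T,g)$, for totally positive semidefinite $T\in\mathrm{Herm}_n(F)$ and $g\in\mathrm{GL}_n(\mathbb A_{E,f})$. We normalize them so that the theta series of a Schwartz function $\phi$ has coefficients $\sum_{Q(x)=T}\phi(xg)$.

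Multiplication of forms is convolution in $T$. By strong approximation for $\mathrm{SU}(n,n)$ and weak approximation for $\mathrm U(1)$, a form is determined by its coefficients with $g_w=1$ at any one prescribed place $w$.

### 2.3. Test functions

For $\phi_w\in\mathcal S(V_w^n)$, consider the doubling integral
$$I_w(\phi_w)=\int_{H(F_w)}\langle h\phi_w,\phi_w\rangle\,\langle hf_w,f_w\rangle\,dh .$$
It converges absolutely because $\pi_w$ is tempered. For $w\notin R$, put $\varphi_w=\mathbf 1_{L_w^n}$. With the usual normalizations,
$$I_w(\varphi_w)=L(1,\pi_w)/b_w.\tag{2.1}$$
Here $L$ is the standard $L$-factor, and $b_w$ is a product of Euler factors of trivial or quadratic characters at $2,\dots,m+1$ [GQT, §11].

For $w\in R$ we have $H(F_w)=\mathrm{GL}_m(F_w)$, and $V_w^n$ consists of pairs $(x_1,x_2)$ of $m\times n$ matrices. The Fourier transform in $x_2$ turns the action into left multiplication on $m\times(m+1)$ matrices, twisted by a positive character. Let $\varphi_w$ be the function whose transform is the characteristic function of a small compact open neighbourhood of $(1_m\mid0)$.

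Then $x_1$ has rank $n$ on the support of $\varphi_w$. Moreover, $\langle h\varphi_w,\varphi_w\rangle$ is nonnegative and supported in the stabilizer of $f_w$, so $I_w(\varphi_w)\neq0$. Put $\varphi=\bigotimes\varphi_w$.

**Lemma 2.3.** *There are finitely many $\varphi_j\in\mathcal S(P^n(\mathbb A_f))$, equal to $\mathbf 1_{L_P^n}$ away from $v_0$, whose theta series $\theta_j\in\mathcal A_{N-m}$ have no common zero on $G(\mathbb A)$.*

*Proof.* Consider a point $\gamma\in G(\mathbb A)$. By approximation, we may assume that its finite components away from $v_0$ lie in the Siegel Levi subgroup. Choose the test function at $v_0$ so that its translate by $\gamma_{v_0}$ is the characteristic function of a small neighbourhood of $0$. As this neighbourhood shrinks, the theta series at $\gamma$ tends to its term indexed by $0$, which is nonzero.

Now exhaust $\mathcal S(P_{v_0}^n)$ by finite-dimensional spaces stable under a fixed compact open subgroup of $G(F_{v_0})$. Their common zero loci form a decreasing sequence of closed subvarieties of one quasi-projective variety, with empty intersection. So one of them is empty. ∎

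We take $K$ to fix $f$ and $\varphi$, and $K'$ to fix all $\varphi\otimes\varphi_j$. We also choose a compact open subgroup $K_G\subset G(\mathbb A_f)$ fixing $\varphi$ and all $\varphi_j$.

### 2.4. Special cycles

Let $Z(T,g)$ be Kudla's special cycle on $S$ with Gram matrix $T$ and weight function $x\mapsto\varphi(xg)$. Define $Z_j(T,g)$ on $S'$ in the same way from $\varphi\otimes\varphi_j$. These are cycles of codimension $n$, defined over $E$. By the rank condition at $v_0$, they vanish for singular $T$, and the $Z_j(T,g)$ meet $S$ properly.

**Theorem 2.4** ([KM]; see [Liu, I, §3]). *The classes of the $Z_j(T,g)$ in $H^{2n}(S'(\mathbb C),\mathbb C)$ are the Fourier coefficients of an element of $\mathcal A_N^{K_G}\otimes H^{2n}(S'(\mathbb C),\mathbb C)$.*

### 2.5. Integral models

Let $v\notin R$ be a finite place of residue characteristic $l$, and fix a place of $E$ above it. By [RSZ, §4] and [LZ, §11], $S$ and $S'$ have smooth projective models $\mathscr S$ and $\mathscr S'$ over the ring of integers $O$ of a finite extension of the completion. Here the auxiliary CM type is chosen to satisfy the matching condition at the split places above $l$. If $u\mid l$, one first scales the forms by a totally positive element that makes the lattices self-dual above $l$.

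The models parametrize polarized abelian schemes $A$ with $O_E$-action and level structure, relative to a fixed CM abelian scheme $A_0$. The map $\iota$ extends by $A\mapsto A\times(A_0\otimes L_P)$.

After shrinking $K'_{v_0}$ towards $K_{v_0}$, we may assume that $\iota$ is a closed immersion over $E$ and on the finitely many models with $v\mid p$. The argument of [De, 1.15] applies, because the $v_0$-adic Tate module determines the product decomposition.

For each finite $w\ne v$, a quasi-homomorphism $x:A_0\to A$ has a realization $\eta_w(x)\in V_w$, well defined up to $K_w$ and compatible with the Hermitian forms. This includes $w\mid l$. At such a place $A_0$ and $A$ have the same signature type, so the homomorphisms between their $w$-divisible groups form an étale local system of self-dual lattices.

Let $\mathscr Z(T,g)$ be the scheme of $n$-tuples $x$ of quasi-homomorphisms such that $Q(x)=T$ and $xg_v$ is integral at $v$ (compare [LZ, §13]). We weight its connected components by $\varphi^v(\eta(x)g^v)$. This defines an element of the vector space $\mathcal C(\mathscr S)$ whose basis is the set of isomorphism classes of connected finite unramified $\mathscr S$-schemes. Its generic fibre gives $Z(T,g)$. Define $\mathscr Z_j(T,g)\in\mathcal C(\mathscr S')$ similarly.

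A quasi-homomorphism $A_0\to A\times(A_0\otimes L_P)$ is a pair $(x,y)$ with $y\in P$. Hence, with the product denoting convolution in $T$,
$$\iota^*\mathscr Z_j=\theta_j\cdot\mathscr Z\qquad\text{in }\mathcal C(\mathscr S).\tag{2.2}$$

**Lemma 2.5.** *The schemes occurring in $\mathscr Z(T,g)$ and $\mathscr Z_j(T,g)$ are étale locally cut out by regular sequences of length $n$. Vertical irreducible components occur only on $\mathscr S$ and only for inert $v$. They are then components of the basic locus.*

*Proof.* Each homomorphism imposes one equation [KR, §3], and the generic fibres have codimension $n$. So it suffices to bound the dimension of the special fibres.

Take a general geometric point of a component of the special fibre, and assume that it is not basic if $v$ is inert. Replace the span of $x$ by its saturation at $v$ in $\mathrm{Hom}(A_0,A)$. Generically, the saturation deforms along the reduced component. It remains saturated in the group of homomorphisms of $v$-divisible groups.

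If $v$ is split, deforming these homomorphisms amounts to lifting $n$ members of a basis of the étale Tate module of a one-dimensional $O_{F_v}$-divisible module. This is a smooth condition of codimension $n$ [HT, Ch. II].

If $v$ is inert, the Hodge–Newton decomposition gives $A[v^\infty]\cong X\times A_0[v^\infty]^a$ with $\mathrm{Hom}(A_0[v^\infty],X)=0$; see [BW]. A saturated family of $n$ homomorphisms is therefore linearly independent in de Rham homology. By Grothendieck–Messing theory, it imposes $n$ independent conditions on the tangent space.

So these components have codimension at least $n$ in the special fibre of the model. The basic locus has dimension $r=2r-(n-1)$ on $\mathscr S$, and dimension $2n<N-1-n$ on $\mathscr S'$ [VW]. The lemma follows. ∎

Now let $v=q$ be inert. Assume that its residue characteristic is odd, differs from $p$, is unramified in $E$, and does not lie below $R\cup\{u\}$.

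**Theorem 2.6** ([VW], [KR, §4], [LZ, §13], [XZ]).

1. *Over the completed maximal unramified extension of $O$, the completion of $\mathscr S$ along the basic locus is $H^{(q)}(F)\backslash\mathcal N\times H(\mathbb A_f^q)/K^q$, where $\mathcal N$ is the unitary Rapoport–Zink space. The cycle $\mathscr Z(T,g)$ is uniformized by the local cycles $\mathcal Z(xg_q)\times\{h\}$, for $x\in(V^{(q)})^n$ with $Q(x)=T$, with weights $\varphi^q(h^{-1}xg^q)$.*
2. *The irreducible components $\mathcal V(\Lambda')$ of $\mathcal N_{\rm red}$ are indexed by the lattices $\Lambda'\in H(F_q)\Lambda$, and $\mathcal V(\Lambda')\subset\mathcal Z(y)$ if and only if $y\in\Lambda'^n$. The components $\mathcal V_h$ of the basic locus are thus indexed by $h\in H^{(q)}(F)\backslash H(\mathbb A_f)/K$.*
3. *If $1$ is a simple root of the characteristic polynomial of $\rho(\mathrm{Frob}_q)$, then the cycle class map from the span of the $\mathcal V_h$ to $H^{2r}(S)(r)$ is injective on the $\pi^\vee$-isotypic part.*

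Part (3) is the main theorem of [XZ] in signature $(2r,1)$. The cycle class map commutes with Hecke operators away from the residue characteristic. Under the hypothesis of (3), Theorem 2.2 therefore gives a vector $e\in\rho^\vee$ with
$$e\ne0,\qquad\mathrm{pr}(\mathrm{cl}\,\mathcal V_h)=f(h)\,e\quad\text{for all }h.\tag{2.3}$$

## 3. Relations among special cycles and Galois extensions

In this section $Z'$ is a finite linear combination of the cycles $Z_j(T,g)$ such that
$$\mathrm{cl}(Z')=0\ \text{ in }H^{2n}(S')(n),\qquad\iota^*Z'=0\ \text{ as a cycle}.\tag{3.1}$$
For $v\notin R$, we write $\mathscr Z'$ for the same combination of the $\mathscr Z_j(T,g)$.

### 3.1. The cohomology of the larger variety

**Lemma 3.1.** *The map $\mathrm{pr}\circ\iota^*$ vanishes on $H^{2r}(S')(r)$. The Abel–Jacobi class of $Z'$ in $H^1(E,H^{2n-1}(S')(n))$ is zero.*

*Proof.* Let $l$ be a large prime that splits completely in $E$, and let $w$ be a place of $E$ above it. Decompose $H^*(S')$ into generalized eigenspaces for the spherical Hecke algebra of $\mathrm{GL}_N(E_w)$. These eigenspaces are Galois stable.

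By the congruence relation [We], the Frobenius eigenvalues on one eigenspace lie among $N$ numbers $l^{(N-1)/2}\alpha_i$. Here the $\alpha_i$ are the Satake parameters, suitably normalized. If $\beta$ occurs in degree $d\le N-1$, then hard Lefschetz shows that the $N-d$ numbers $\beta,l\beta,\dots,l^{N-1-d}\beta$ occur in the same eigenspace.

Since $2(N-2r)>N$, Frobenius has at most one eigenvalue in degree $2r$ on each eigenspace. By (A), we can choose $w$ so that $\rho(\mathrm{Frob}_w)$ has two distinct eigenvalues. As $\rho$ is irreducible, the first claim follows.

The unramified theta correspondence [Liu, II, Appendix] shows that the standard Schwartz function at $w$ is killed by every Hecke operator that vanishes on all parameters containing the segment
$$l^{(N-2n-1)/2},\ l^{(N-2n-3)/2},\ \dots,\ l^{-(N-2n-1)/2}.$$
For large $l$, such operators kill $Z'$.

The segment contributes $N-2n$ numbers $l^{(N-1)/2}\alpha_i$ of even weight. An eigenspace that occurs in degree $2n-1$ requires $N-2n+1$ numbers of odd weight. Since $2N-4n+1>N$, its parameter does not contain the segment. So some Hecke operator kills $Z'$ and is invertible on $H^{2n-1}(S')$. The Abel–Jacobi map is Hecke equivariant, and the second claim follows. ∎

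### 3.2. The extension class

Let $W'$ be the union of the supports of the special cycles occurring in $Z'$, and let $W=W'\cap S$. Both have codimension $n$. By purity, $H^{2n-1}_{W'}(S',S)=0$, and $Z'$ has a unique lift $z\in H^{2n}_{W'}(S',S)(n)$.

By (3.1), the image of $z$ in $H^{2n}(S',S)(n)$ lies in a quotient of $H^{2n-1}(S)(n)$. This quotient has weight $-1$ and the image is Galois invariant, so the image is zero. The preimage of the line through $z$ in $H^{2n-1}(S'\smallsetminus W',S\smallsetminus W)(n)$ thus defines an extension
$$0\to B\to\mathcal E\to\overline{\mathbb Q}_p\to0,\qquad B=H^{2n-1}(S',S)(n).$$

Let $B_0\subset B$ be the image of $H^{2r}(S)(n)$. The quotient $B/B_0$ embeds in $H^{2n-1}(S')(n)$. The image of $[\mathcal E]$ in $H^1(E,H^{2n-1}(S')(n))$ is the Abel–Jacobi class of $Z'$, which vanishes.

Representations of weight $-1$ have no invariants. Hence $[\mathcal E]$ comes from a unique class in $H^1(E,B_0)$, represented by a subrepresentation of $\mathcal E$. By Lemma 3.1, $\mathrm{pr}$ induces a map $B_0\to\rho^\vee(1)$. We obtain a class
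$$\kappa(Z')\in H^1(E,\rho^\vee(1)).$$

The lift $z$ also exists uniquely in absolute cohomology with supports. After forgetting supports, its class in $H^1(E,B)$ is $\pm[\mathcal E]$, as in [Ja, §9].

### 3.3. Local properties

**Proposition 3.2.** *Let $w$ be a finite place of $E$ above $v$, and put $\kappa=\kappa(Z')$.*

1. *If $w\mid p$, then $\kappa\in H^1_g(E_w,\rho^\vee(1))$.*
2. *Let $v\notin R$ and $w\nmid p$, and let $Y$ be the vertical cycle defined by $\iota^*\mathscr Z'$. Then $\kappa$ is unramified at $w$ if and only if $\mathrm{pr}(\mathrm{cl}\,Y)=0$.*
3. *Let $v\notin R$ and $w\mid p$. If $\iota^*\mathscr Z'=0$ in $\mathcal C(\mathscr S)$, then $\kappa\in H^1_f(E_w,\rho^\vee(1))$.*

*Proof.* Part (1) holds because the cohomology of a pair of varieties is de Rham [Be]. The other two claims may be checked over a finite extension of $E_w$.

(2) Replace $O$ by its strict henselization, and let $I$ be the inertia group. By smooth proper base change, $I$ acts trivially on $B$. The isomorphism $H^1(I,B)\cong B(-1)$ is induced, up to sign, by the boundary map from the generic fibre to the special fibre.

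For $X=\mathscr S'$ or $\mathscr S$, let $X_s$ and $X_\eta$ be the two fibres. Let $C\subset X$ be the union of $X_s$ with $W'$ or $W$, respectively. Restriction gives a morphism between the two triangles of absolute cohomology
$$R\Gamma_{X_s}(X)\to R\Gamma_C(X)\to R\Gamma_{C_\eta}(X_\eta).$$

The class of $\mathscr Z'$ in $H^{2n}_C(\mathscr S')(n)$ lifts the class of $Z'$. The intersections are proper by Lemma 2.5, so its restriction to $\mathscr S$ is the image of
$$\mathrm{cl}\,Y\in H^{2n}_{\mathscr S_s}(\mathscr S)(n)=H^{2r}(S)(r).$$
Now pass to the triangle of mapping fibres. The boundary of $z$ is then, up to sign, the image of $\mathrm{cl}\,Y$ in $B(-1)$. Applying $\mathrm{pr}$ proves (2).

(3) Write $\mathscr Z'$ as a linear combination of differences $\mathscr Y_+-\mathscr Y_-$. Here $\mathscr Y_\pm$ are disjoint unions of components of special cycles with $\iota^*\mathscr Y_+\cong\iota^*\mathscr Y_-$. Let $\mathcal F_\pm$ be the direct images of their structure sheaves. By Lemma 2.5, $L\iota^*\mathcal F_+\cong L\iota^*\mathcal F_-$.

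Let $\mathscr D=\mathscr S'\sqcup_{\mathscr S}\mathscr S'$, with generic fibre $D$. It is finite over $\mathscr S'$, hence projective. By Milnor patching, the pairs $(\mathcal F_+,\mathcal F_-)$ and $(\mathcal F_-,\mathcal F_-)$ define perfect complexes on $\mathscr D$. Take the difference of their $n$-th Chern characters with supports on $D$, and form the same linear combination.

The result restricts to $(\mathrm{cl}\,Z',0)$ on the two copies of $S'$. By purity and the Mayer–Vietoris sequence, it is the image of $z$ under the map $H^*(S',S)\to H^*(D)$. This map is split injective, because $D$ retracts onto the second copy of $S'$.

Perfect complexes on $\mathscr D$ are resolved by vector bundles, and these become globally generated after twisting. So the image of $z$ in absolute cohomology is pulled back along a morphism $\mathscr D\to\mathscr G$, where $\mathscr G$ is a product of Grassmannians over $O$.

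Since $\mathscr G$ has no odd cohomology, the image of $[\mathcal E]$ with coefficients in $H^{2n-1}(D)(n)$ is represented by a subquotient of $H^{2n}(\mathscr G_\eta,D)(n)$. This group and $B$ are cohomology groups of finite diagrams of smooth projective $O$-schemes. They are crystalline, because the crystalline comparison map is functorial on complexes [Be]. Hence $\mathcal E$ is crystalline, and so is its subquotient representing $\kappa$. ∎

## 4. Construction of ramified classes

The goal of this section is the following result.

**Theorem 4.1.** *Make Assumption 2.1. Consider the inert places $q$ for which $1$ is a simple root of the characteristic polynomial of $\rho(\mathrm{Frob}_q)$. For all but finitely many of them, there is a class $\kappa_q\in H^1(E,\rho^\vee(1))$ that is ramified at $q$ and lies in $H^1_f$ at every other finite place.*

### 4.1. Lifting relations among Fourier coefficients

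Choose a compact open subgroup $\mathfrak L\subset\mathrm{Herm}_n(\mathbb A_f)$ such that the coefficients of all $K_G$-invariant forms, and all the cycles of Section 2, vanish unless $g^*Tg\in\mathfrak L$. Let $\mathbb F$ be the ring, under convolution, of all families $a(T,g)$ of complex numbers with this support.

A *functional* is a finite linear combination of evaluations $a\mapsto a(T,g)$. Functionals can also be applied to families of cycles.

**Lemma 4.2.** *Let $\ell$ be a functional that kills $\mathcal A_m^{K_G}$. Then there are functionals $\ell_j$ killing $\mathcal A_N^{K_G}$ such that $\ell(a)=\sum_j\ell_j(\theta_ja)$ for all $a\in\mathbb F$.*

*Proof.* The space $\mathbb F$ is the full dual of the space of functionals, and $\mathcal A_N^{K_G}$ is finite-dimensional. So it suffices to show that if $\Phi_j=\theta_ja$ lies in $\mathcal A_N^{K_G}$ for all $j$, then $a\in\mathcal A_m^{K_G}$.

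We have $\theta_i\Phi_j=\theta_j\Phi_i$. By Lemma 2.3 and Koecher's principle, the quotients $\Phi_j/\theta_j$ glue to a form $\Phi\in\mathcal A_m^{K_G}$. Then $\theta_j(\Phi-a)=0$ for all $j$. For fixed $g$, the formal series in $T$ form an integral domain, and some $\theta_j(\cdot,g)$ is nonzero. Hence $a=\Phi$. ∎

### 4.2. A Hecke projector

Let $\Sigma\supset R\cup\{u\}$ be a finite set of places outside which $K_G$ and the Weil representation are unramified. Let $\mathbb T$ be the spherical Hecke algebra of $G$ away from $\Sigma$. It acts on theta lifts of $\pi$ with standard test functions through a character $\lambda$. The base change of $\lambda$ is
$$\chi^m\otimes(\Pi'\boxplus\mathbf 1),\qquad\Pi'=\Pi\text{ or }\Pi^\vee;\tag{4.1}$$
see [Liu, II, Appendix].

**Lemma 4.3.** *There is $t\in\mathbb T$ with $\lambda(t)=1$ such that every element of $t\mathcal A_m^{K_G}$ is a cusp form on which $\mathbb T$ acts through $\lambda$.*

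*Proof.* Since $\mathcal A_m^{K_G}$ is finite-dimensional, we can choose $t$ with $\lambda(t)=1$ whose image lies in the generalized $\lambda$-eigenspace.

Suppose that this eigenspace contains a noncuspidal form. Iterating the Siegel $\Phi$-operator, we find that $\lambda$ is induced from Hecke characters $\mu_1,\dots,\mu_b$, with $b\geq1$, and a cuspidal representation of $\mathrm U(n-b,n-b)$. The latter has an isobaric base change [Mok]. So the base change of $\lambda$ has at least two Hecke characters, $\mu_1$ and $\mu_1^{-c}$, among its cuspidal constituents. But (4.1) has exactly one, which contradicts [JS].

The generalized eigenspace is therefore cuspidal, and $\mathbb T$ acts on it semisimply. ∎

From now on, $q$ is as in Theorem 2.6. We also require that it lie outside $\Sigma$ and not be one of the finitely many places involved in $t$.

### 4.3. A Fourier coefficient that vanishes

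For a lattice $M$ with $O_{E_q}^n\subset M\subset\varpi_q^{-1}O_{E_q}^n$, choose $b_M\in\mathrm{GL}_n(E_q)$ with $M=b_MO_{E_q}^n$. Let $\mu(M)$ be the Möbius function of this poset, so that $\mu(O_{E_q}^n)=1$. Then
$$\varphi_q^{\rm prim}(x)=\sum_M\mu(M)\,\varphi_q(xb_M)$$
is the characteristic function of the tuples in $L_q^n$ that are linearly independent modulo $\varpi_q$.

The nondegenerate Hermitian space $L_q/\varpi_qL_q$ has dimension $2r+1$, so it has no totally isotropic subspace of dimension $r+1$. Therefore
$$\varphi_q^{\rm prim}(x)=0\quad\text{whenever }Q(x)\equiv0\pmod{\varpi_q}.\tag{4.2}$$

**Lemma 4.4.** *If $T\equiv0\pmod{\varpi_q}$, $g_q=1$ and $\Phi\in t\mathcal A_m^{K_G}$, then $\sum_M\mu(M)\,\Phi(T,gb_M)=0$.*

*Proof.* We may assume $\Phi\ne0$. The space of cusp forms is semisimple, so $\Phi$ generates the irreducible spherical representation of $G(F_q)$ with Hecke character $\lambda_q$.

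Since $I_q(\varphi_q)\ne0$, the character $\lambda_q$ kills the annihilator of $\varphi_q$ in the spherical Hecke algebra. The $G(F_q)$-module generated by $\varphi_q$ therefore maps onto this spherical representation, with $\varphi_q\mapsto\Phi$.

Compose this map with the Fourier coefficient at $(T,g)$. We get a linear form that transforms under the Siegel unipotent group by the character attached to $T$. Its value at $\varphi_q^{\rm prim}$ is the sum in the lemma. By (4.2), averaging $\varphi_q^{\rm prim}$ against this character over a large compact unipotent subgroup gives zero. So the value is zero. ∎

### 4.4. A Fourier coefficient that does not vanish

Let $\varphi_q^\flat$ be the characteristic function of the set of $x\in\Lambda^n$ for which $\varpi_q^{-1}Q(x)$ is invertible over $O_{E_q}$. Let $\Theta\in\mathcal A_m$ be the theta lift of $f$ from $H^{(q)}$ with test function $\varphi^q\otimes\varphi_q^\flat$. Up to a nonzero constant, its coefficients are
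$$\Theta(T,g)=\sum_{h\in H^{(q)}(F)\backslash H(\mathbb A_f)/K}f(h)\sum_{\substack{x\in(V^{(q)})^n\\Q(x)=T}}(\varphi^q\otimes\varphi_q^\flat)(h^{-1}xg).\tag{4.3}$$

**Lemma 4.5.** *If the norm $|q|$ is large enough, there are $T$ and $g$ with $T\equiv0\pmod{\varpi_q}$, $g_q=1$ and $\Theta(T,g)\ne0$.*

*Proof.* By Section 2.2 and the support of $\varphi_q^\flat$, it suffices to prove $\Theta\ne0$.

The lifts of $\pi$ to $\mathrm U(i,i)$ vanish for $i<n$. Otherwise the first nonzero lift would be cuspidal, and its base change would exhibit a Hecke character as an isobaric constituent of $\Pi$.

So the Rallis inner product formula [GQT, §11] applies. It expresses $\|\Theta\|^2$ as a nonzero multiple of
$$L^{R\cup\{q\}}(1,\pi)\cdot I_q(\varphi_q^\flat)\prod_{w\in R}I_w(\varphi_w).$$
The $L$-value is nonzero by [JS], and the factors at $R$ are nonzero by construction.

It remains to treat $I_q(\varphi_q^\flat)$. Normalize $\|f_q\|$, $\|\mathbf 1_{\Lambda^n}\|$ and $\mathrm{vol}(K_q)$ to be $1$. The contribution of $K_q$ to the integral is $\|\varphi_q^\flat\|^2=1+O(|q|^{-1})$.

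Let $\Xi$ be Harish-Chandra's spherical function. Temperedness gives $|\langle hf_q,f_q\rangle|\le\Xi(h)$, and we have $0\le\varphi_q^\flat\le\mathbf 1_{\Lambda^n}$. So the remaining contribution is at most
$$\int_{H(F_q)}\langle h\mathbf 1_{\Lambda^n},\mathbf 1_{\Lambda^n}\rangle\,\Xi(h)\,dh-1=\frac{(1-|q|^{-2})^{-m}}{b_q}-1=O(|q|^{-2})$$
in absolute value. Here we used (2.1) for the trivial Satake parameter. The implied constants depend only on $m$, so $I_q(\varphi_q^\flat)\ne0$ for large $|q|$. ∎

### 4.5. Proof of Theorem 4.1

Take $T$ and $g$ from Lemma 4.5. By the Iwasawa decomposition, there are finitely many constants $c_i$ and elements $g_i$, with $g_{i,q}=1$, such that
$$(t\Phi)(T,gb)=\sum_ic_i\,\Phi(T,g_ib).$$
This holds for all $b\in\mathrm{GL}_n(E_q)$ and all $\Phi\in\mathcal A_m$ that are spherical at the places involved in $t$. Define
$$\ell(a)=\sum_{i,M}c_i\,\mu(M)\,a(T,g_ib_M).$$

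By Lemma 4.4, $\ell$ kills $\mathcal A_m^{K_G}$. Choose $\ell_j$ as in Lemma 4.2, and put $Z'=\sum_j\ell_j(Z_j)$. This cycle is homologically trivial by Theorem 2.4. For every $v\notin R$, equation (2.2) gives
$$\iota^*\mathscr Z'=\ell(\mathscr Z)\quad\text{in }\mathcal C(\mathscr S).$$

*Places $v\notin R\cup\{q\}$.* The scheme underlying $\mathscr Z(T,g_ib_M)$ does not depend on $M$. Summing its weights over $M$ produces the factor $\varphi_q^{\rm prim}(\eta_q(x))$, which is zero by (4.2). So $\ell(\mathscr Z)=0$.

In particular $\iota^*Z'=0$, and we may define $\kappa_q=\kappa(Z')$. By Proposition 3.2, it lies in $H^1_f$ at all places above these $v$.

*Places $w$ above $R$.* If $w\nmid p$, the absence of a pole gives $H^1_f(E_w,\rho)=0$. By local duality, every class in $H^1(E_w,\rho^\vee(1))$ then lies in $H^1_f$. If $w\mid p$, the absence of a pole gives $D_{\rm cris}(\rho)^{\phi=1}=0$. Hence $H^1_g=H^1_f$ for $\rho^\vee(1)$ [BK, §3], and Proposition 3.2(1) applies.

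*The place $q$.* Let $Y$ be the cycle defined by $\ell(\mathscr Z)$ on the model at $q$. It is vertical, so by Lemma 2.5 it is a linear combination of the $\mathcal V_h$. We compute the coefficients with Theorem 2.6.

Let $Q(x)=T$, and note that $\varpi_q^{-1}T$ is invertible over $O_{E_q}$ because $\Theta(T,g)\neq0$. If $M\ne O_{E_q}^n$, then $\det Q(xb_M)$ has valuation less than $n$. The form on each $\Lambda'\in H(F_q)\Lambda$ is divisible by $\varpi_q$, so $xb_M\notin\Lambda'^n$. Thus only $M=O_{E_q}^n$ contributes.

By Witt's theorem for unimodular Hermitian lattices, $H(F_q)$ acts transitively on the pairs $(\Lambda',x)$ with $x\in\Lambda'^n$ and $Q(x)=T$. The multiplicity of $\mathcal V(\Lambda')$ in $\mathcal Z(x)$ is therefore one positive integer $d$, independent of the pair. The coefficient of $\mathcal V_h$ in $Y$ is
$$d\sum_ic_i\sum_{Q(x)=T}(\varphi^q\otimes\varphi_q^\flat)(h^{-1}xg_i).$$

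By (2.3) and (4.3), $\mathrm{pr}(\mathrm{cl}\,Y)$ is a nonzero multiple of
$$\sum_ic_i\,\Theta(T,g_i)\,e=(t\Theta)(T,g)\,e=\Theta(T,g)\,e\ne0 .$$
Proposition 3.2(2) shows that $\kappa_q$ is ramified at $q$. ∎

## 5. Proof of Theorem 1.1

We return to the setting of Section 1.1.

### 5.1. Base change

Let $k^+$ be the maximal totally real subfield of $k$. Let $D/k^+$ be a finite Galois extension containing $k$ with $\rho(G_D)\subset\mathbf G^\circ$.

Let $R_0$ consist of the places of $k^+$ below the places with nonzero monodromy, together with one place below a place as in the first part of (B). Since $\Pi^c\cong\Pi^\vee$ and $\Pi$ is unitary, no local factor above $R_0$ has a pole at $0$.

By [CHT, Lemma 4.1.2], there is a totally real solvable extension $F_1/k^+$ with the following properties:

* it is linearly disjoint from $D$;
* the places of $R_0$ split completely in it;
* over $kF_1$, the parameter of $\Pi$ is unramified away from $R_0$.

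Let $\mathcal P$ be the set of primes that divide $2p$, ramify in $DF_1$, or lie below $R_0$. Choose distinct primes $l_1,l_2,l_3\equiv-1\pmod{8\prod_{l\in\mathcal P}l}$ with
$$l_2\equiv-1\pmod{l_1},\qquad l_3\equiv-1\pmod{l_2},\qquad l_3\equiv1\pmod{l_1}.$$
Every prime of $\mathcal P$ splits in each $\mathbb Q(\sqrt{-l_i})$. Moreover, $l_i$ splits in $\mathbb Q(\sqrt{-l_{i+1}})$, with indices taken modulo $3$.

Put $E=kF_1(\sqrt{-l_1},\sqrt{-l_2},\sqrt{-l_3})$. This field is linearly disjoint from $D$ over $k$, so $\rho(G_E)$ is Zariski dense in $\mathbf G$. In particular, the base change of $\Pi$ to $E$ [AC] is cuspidal. The completions above $R_0$ are unchanged. So Assumption 2.1 holds, with $R$ the set of places of $F=E^+$ above $R_0$.

### 5.2. The choice of an inert prime

**Lemma 5.1.** *Let $0\ne\sigma\in H^1_f(k,\rho)$. There are infinitely many places $q$ inert in $E/F$ such that $1$ is a simple root of the characteristic polynomial of $\rho(\mathrm{Frob}_q)$ and $\sigma$ is nonzero in $H^1(E_q,\rho)$.*

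*Proof.* Lift $c$ to a complex conjugation in $G_F$. There is a matrix $A$ with $\rho(cgc)=A\,{}^t\!\rho(g)^{-1}A^{-1}$ for $g\in G_E$. It is symmetric by Schur's lemma, since $m$ is odd. For $\gamma=gc$ we have
$$\rho(\gamma^2)=C\,{}^tC^{-1},\qquad C=\rho(g)A .$$
This matrix has the eigenvalue $1$, because $C-{}^tC$ is singular.

We first find $\gamma\in G_F\smallsetminus G_E$ for which this eigenvalue is a simple root. By (A) and [Ka, 11.6], the derived group $\mathbf G'$ of $\mathbf G^\circ$ is $\mathrm{SL}_m$, $\mathrm{SO}_m$, $G_2$ or $\mathrm{PGL}_2$. If it is $\mathrm{SL}_m$, a general $C\in\mathbf G'A$ has the required property.

In the other cases, $\mathbf G'$ preserves a symmetric matrix $J$ and has no outer automorphisms. Since $AJ^{-1}$ normalizes $\mathbf G'$, the set $\mathbf G'A$ is a scalar multiple of $\mathbf G'J$. For $C=xJ$ we get $C\,{}^tC^{-1}=x^2$. A general $x\in\mathbf G'$ has the required property, as one sees on $\mathrm{Sym}^{m-1}\mathrm{SL}_2$.

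Zariski density now gives $\gamma$. If $k$ is totally real, then $\rho(G_F\smallsetminus G_E)$ is dense in $\mathbf G\subset\mathrm O_m$, and we can also require $\rho(\gamma)\in\mathrm{SO}_m$. Let $\xi$ be a nonzero linear form that kills the image of $\rho(\gamma^2)-1$.

Let $\Delta$ be the kernel of $\rho|_{G_E}$, which is normal in $G_F$. The Lie algebra of $\rho(G_E)$ is reductive, and it acts semisimply and without invariants. Hence $H^1(\rho(G_E),\rho)=0$. So $\sigma$ restricts to a nonzero homomorphism on $\Delta$, whose image spans $\rho$. For $h\in\Delta$, we have $\rho((h\gamma)^2)=\rho(\gamma^2)$ and
$$\sigma((h\gamma)^2)=\sigma(h)+\sigma(\gamma h\gamma^{-1})+\sigma(\gamma^2).$$

The function $h\mapsto\xi(\sigma(h)+\sigma(\gamma h\gamma^{-1}))$ is not identically zero. If $k$ is totally real, it equals $2\xi(\sigma(h))$. If $k$ is CM, then $\rho$ and $\rho^\gamma\cong\rho^\vee$ are irreducible and not isomorphic, so the pairs $(\sigma(h),\sigma(\gamma h\gamma^{-1}))$ span their direct sum.

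After replacing $\gamma$ by some $h\gamma$, we therefore have $\sigma(\gamma^2)\notin\operatorname{im}(\rho(\gamma^2)-1)$. Together with the simplicity of the root, this is an open and conjugation invariant condition on $\gamma$. The Chebotarev density theorem completes the proof. ∎

### 5.3. Global duality

*Proof of Theorem 1.1.* Suppose that $0\neq\sigma\in H^1_f(k,\rho)$. Choose a place $q$ from Lemma 5.1 to which Theorem 4.1 applies. The sum of the local Tate pairings of $\sigma|_{G_E}$ and $\kappa_q$ is zero.

Away from $q$, each term vanishes, because the groups $H^1_f$ are orthogonal. At $q$, the pairing between $H^1_f(E_q,\rho)$ and $H^1(E_q,\rho^\vee(1))/H^1_f$ is a perfect pairing of lines, and both classes are nonzero. This is a contradiction, so $H^1_f(k,\rho)=0$.

The Poitou–Tate formula [FPR, II.2.2] now gives
$$\dim H^1_f(k,\rho^\vee(1))=\sum_{v\mid\infty}\bigl(\dim\rho^{G_{k_v}}-r\,[k_v:\mathbb R]\bigr).$$
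By the functional equation and $L(1,\Pi^\vee)\neq0$, the order of $L(s,\rho)$ at $0$ is the order of the pole of its archimedean factor. We compare the two place by place.

At a complex place, the factor is $\prod_{|j|\le r}\Gamma_{\mathbb C}(s+|j|)$, and both contributions equal $1$.

At a real place, the factor is $\Gamma_{\mathbb R}(s+\epsilon)\prod_{j=1}^r\Gamma_{\mathbb C}(s+j)$ with $\epsilon\in\{0,1\}$. Complex conjugation has trace $\pm1$ on $\rho$ [Ta]. Comparing $\det\rho$ with the central character shows that this trace is $(-1)^\epsilon$. Both contributions then equal $1-\epsilon$. ∎

### 5.4. Consequences

*Proof of Corollary 1.2.* By [NT2] and quadratic base change, $\rho$ comes from a representation $\Pi$ as in Section 1.1. The identity component of $\mathbf G$ is $\mathrm{Sym}^{2r}\mathrm{SL}_2$, and $\rho$ is not self-dual because $\psi^2\ne1$. This gives (A).

Since $\psi\ne1$, some Frobenius element has no eigenvalue $1$. The monodromy is nonzero only at places of potentially multiplicative reduction. There $\Pi_v$ is a unitary twist of the Steinberg representation, so any pole of its $L$-factor has real part $-r$. This gives (B), and Theorem 1.1 applies. ∎
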